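\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\CC}{\mathcal C}
\newcommand{\PP}{\mathcal P}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\les}{\lesssim}
\newcommand{\bp}{\bar\psi}
\newcommand{\td}{\tilde d}
\newcommand{\ve}{\varepsilon}

\title{Global regularity for critical SQG in arbitrary bounded simply connected domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the critical dissipative SQG equation has a unique global bounded solution, for Lipschitz data of any size vanishing on the boundary, in every bounded simply connected planar domain. More generally, it suffices that the components of the complement have diameters bounded below. No regularity of the boundary is assumed. The solution is smooth inside the domain and H\"older continuous up to the boundary. The proof uses barriers built from the stream function, which are controlled by the Alt--Caffarelli--Friedman monotonicity formula.
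\end{abstract}
\maketitle

\section{Introduction}

The surface quasigeostrophic (SQG) equation comes from geophysics, and has served since \cite{cmt} as a planar model for singularity formation in fluids. With dissipation of order one it is critical. In the absence of boundaries, global regularity in the critical case is due to Caffarelli and Vasseur \cite{cv} and to Kiselev, Nazarov and Volberg \cite{knv}. A proof by nonlinear maximum principles is in \cite{cvi}.

In a bounded open set $\Omega\subset\R^2$ the equation reads
\begin{equation}\label{sqg}
\pa_t\theta+u\cdot\na\theta+\La\theta=0,\qquad u=\na^\perp\psi,\qquad \psi=\La^{-1}\theta,
\end{equation}
where $\La$ is the square root of the Dirichlet Laplacian. Constantin and Ignatova constructed weak solutions and proved interior and conditional boundary estimates \cite{ci1,ci2,ci3}. Stokols and Vasseur \cite{sv} constructed solutions that are H\"older continuous up to a $C^{2,\beta}$ boundary. Constantin, Ignatova and Nguyen \cite{cin} proved global existence and uniqueness when $\pa\Omega$ is smooth and $\theta_0\in H^1_0\cap H^m$, $m>5/2$, and also for H\"older data vanishing on $\pa\Omega$. Abdo and Lin \cite{al} treat forcing and $H^1_0$ data, again in smooth domains.

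The proof in \cite{cin} flattens the boundary and reflects the equation across it. In a rough domain this is not possible, and the equation itself changes character. Write $d=d(x)=\operatorname{dist}(x,\pa\Omega)$. Near the tip of a slit $\psi$ is typically of size $d^{1/2}$, so $|u|\sim d^{-1/2}$. The local P\'eclet number $|\psi|/d$ is then unbounded, and the drift is supercritical. In a general simply connected domain such behavior occurs at many places and scales. We show that the problem is nevertheless globally well posed.

\subsection{Main results and outline of the proofs}

Our only assumption on the bounded open set $\Omega$ is that, for some $r_0>0$,
\begin{equation}\label{dom}
\text{every connected component of $\R^2\setminus\Omega$ has diameter at least $r_0$.}
\end{equation}
This holds for all simply connected domains, and for all finitely connected domains without punctures. Slits, cusps, spirals, chains of rooms with arbitrarily narrow passages, and boundaries of positive area are allowed.

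A \emph{bounded weak solution} is a function $\theta\in L^\infty(\Omega\times(0,\infty))\cap L^2_{loc}([0,\infty);\mathcal D(\La^{1/2}))$ which is weakly continuous in $t\ge0$ and solves \eqref{sqg} in the sense of distributions in $\Omega\times(0,\infty)$.

\begin{thm}\label{main}
Let $\Omega\subset\R^2$ be a bounded open set satisfying \eqref{dom}. Let $\theta_0$ be Lipschitz on $\R^2$ and vanish outside $\Omega$. Then \eqref{sqg} has exactly one bounded weak solution with initial data $\theta_0$. In $\Omega\times(0,\infty)$ it is $C^1$ in $t$ and $C^\infty$ in $x$. It vanishes on $\pa\Omega$, and
\[
\|\theta(t)\|_{C^{\alpha'}(\overline\Omega)}\le Ce^{-ct}\qquad(t\ge0).
\]
The positive constants $\alpha',c,C$ depend only on $r_0$, $\operatorname{diam}\Omega$ and $\|\na\theta_0\|_{L^\infty}$.
\end{thm}

In a smooth domain these data include $H^1_0\cap H^m$, $m>5/2$. We do not know whether \eqref{dom} can be dropped: domains with arbitrarily small holes are not covered. Theorem \ref{main} rests on an a priori estimate, which says in particular that $\theta$ is small wherever the P\'eclet number is large.

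\begin{thm}\label{apriori}
Let $\theta$ be a bounded weak solution with data as in Theorem \ref{main}. There are $\alpha\in(0,1)$ and $C$, and for each $\beta\in(0,1)$ a constant $C_\beta$, such that in $\Omega\times[0,\infty)$
\begin{equation}\label{ap}
|\theta|\le Cd^\alpha,\qquad |\theta|\le C_\beta\Big(\frac d{d+|\psi|}\Big)^\beta .
\end{equation}
\end{thm}

Since $u\cdot\na\psi=0$, functions of $\psi$ are natural barriers. Lyapunov functions of this kind were used for the Euler equations with vorticity of one sign in singular domains \cite{la,hz}. Here $\psi$ changes sign, and a fast current along a nodal line could carry $\theta$ to the boundary.

Let $N_r$ be the P\'eclet number at scale $r$ and let $J_r=\sum_{\rho\ge r}N_\rho$, summed over dyadic scales. The monotonicity formula of \cite{acf}, applied to the harmonic extension of $\psi$, bounds the product of the P\'eclet numbers of $\psi_+$ and $\psi_-$ by $J_r$. So a current along a nodal line has speed at most $J_r/N_r$, and it loses a fraction $N_r/J_r$ of $\theta$ while crossing scale $r$. These fractions add up to about $\log J_r$. We turn this into a barrier and obtain $|\theta|\les J^{-c}$ for some $c>0$. A second comparison argument raises the exponent to almost $2$. That makes the error in the monotonicity formula summable, and \eqref{ap} follows.

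For uniqueness we estimate the difference of two solutions in $L^p$ with $p$ close to $1$. This needs slightly less than one derivative of $\theta$, and so costs slightly less than one power of the P\'eclet number. The second bound in \eqref{ap} pays for that.

Section \ref{prel} contains notation and linear estimates. Section \ref{two} gives the two-phase bounds for $\psi$, and Section \ref{evo} estimates its evolution. The barriers are constructed in Section \ref{bar}. Theorem \ref{apriori} is proved in Section \ref{hol} and Theorem \ref{main} in Section \ref{uni}. The appendices contain an interior estimate and a weighted bound for Green potentials.

\section{Preliminaries}\label{prel}

By scaling we assume $\operatorname{diam}\Omega\le1$ and $r_0\le1$. Functions on $\Omega$ are extended by zero. Sums over radii run over dyadic numbers, and a radius used as an index is rounded up to a dyadic one. We fix a smooth function $\td$ with $d\le\td\les d$ and $|\na^j\td|\les d^{1-j}$. We also fix a smooth even cutoff $0\le\chi\le1$, supported in $(-1,1)$ and equal to $1$ on $[-\frac12,\frac12]$.

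Until Section \ref{uni}, $\theta$ is any bounded weak solution with data as in Theorem \ref{main}, $M=\|\theta\|_{L^\infty}$, and $D_t=\pa_t+u\cdot\na$. Implicit constants depend on $r_0$, $\|\na\theta_0\|_{L^\infty}$, $M$ and the exponents involved.

\subsection{The operator $\La$}
Let $H$ be the kernel of the Dirichlet heat semigroup $e^{\sigma\Delta}$, let $G$ be the Green function, and let $\La_0=\sqrt{-\Delta}$ on $\R^2$. For bounded $f$ that is $C^2$ near $x$,
\[
\La f(x)=\frac1{2\sqrt\pi}\int_0^\infty(f-e^{\sigma\Delta}f)(x)\frac{d\sigma}{\sigma^{3/2}}
=f(x)\La1(x)+\mathrm{p.v.}\!\int(f(x)-f(y))k(x,y)\,dy .
\]
Here $0\le k\les|x-y|^{-3}$, and $k\gtrsim|x-y|^{-3}$ if $|x-y|\le d(x)/2$. By subordination, the kernel of $e^{-z\La}$ is at most $zk$. The function $e^{-z\La}f(x)$ is harmonic in $(x,z)$. Harnack's inequality and reflection across $z=0$ therefore give
\begin{equation}\label{kP}
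\int_{|y-x|>d/4}k(x,y)f(y)\,dy\les d^{-1}e^{-d\La}f(x)\qquad(f\ge0).
\end{equation}
Similarly, $|\La f(x)|\les d^{-1}\sum_{j\le2}d^j\|\na^jf\|_{L^\infty}$ if $f$ is supported in $B(x,d/2)$.

Let $\CC=\Omega\times\R$. By \eqref{dom} and Beurling's projection theorem \cite[Ch.~III]{gm}, planar Brownian motion from $x$ leaves $B(x,\rho)$ before it leaves $\Omega$ with probability $\les\sqrt{d/\rho}$. Summing over dyadic radii, its mean exit time from $\Omega\cap B(x,\rho)$ is $\les\rho^2\sqrt{d/\rho}$. Doob's inequality for the vertical coordinate then gives
\begin{equation}\label{beu}
\mathbb P\big(\text{Brownian motion from $(x,z)$ reaches distance $\rho$ within }\CC\big)\les\sqrt{d/\rho}.
\end{equation}
By the strong Markov property, $\int_{|y-x|>\rho}H(\sigma,x,y)dy\les\sqrt{d/\rho}\,e^{-c\rho^2/\sigma}$. Hence
\begin{equation}\label{tails}
e^{\rho^2\Delta}1+e^{-\rho\La}1\les\sqrt{d/\rho},\qquad
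\int_{|y-x|>\rho}k(x,y)\,dy\les\rho^{-1}\sqrt{d/\rho},\qquad \La1\gtrsim d^{-1}.
\end{equation}
The function $U=\int_0^\infty\sigma^{-7/8}e^{\sigma\Delta}1\,d\sigma$ is a strong barrier in the sense of \cite{an}:
\begin{equation}\label{U}
U\approx d^{1/4},\qquad-\Delta U=\tfrac78\int_0^\infty\sigma^{-15/8}(1-e^{\sigma\Delta}1)\,d\sigma\gtrsim U/d^2 .
\end{equation}
Let $\BB(x,\rho)\subset\R^3$ be the ball of radius $\rho$ about $(x,0)$. If $F$ is harmonic in $\CC\cap\BB(x,2\rho)$ and vanishes on $\pa\CC$, Caccioppoli's inequality for $F$ and $\pa_zF$ gives
\begin{equation}\label{cac}
\|\na F(\cdot,0)\|_{L^2(B(x,\rho))}\les\sup_{\BB(x,2\rho)}|F| .
\end{equation}

\subsection{The stream function}
Put
\[
\Psi(x,z)=e^{-|z|\La}\psi(x),\qquad \bp(x)=\Psi(x,\td(x)),\qquad \tau=d+|\psi| .
\]
Then $\Delta\Psi=-2\theta\,\delta_{\{z=0\}}$ in $\CC$, $|\Psi-\psi|\le M|z|$, and $|\Psi|\les\sqrt d$. For $x\in\R^2$,
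\begin{equation}\label{sub}
\sup_{\BB(x,\rho)}|\Psi|+\|u\|_{L^2(B(x,\rho))}\les\rho+\rho^{-2}\int_{B(x,4\rho)}|\psi| .
\end{equation}
The first bound holds because $|\Psi|+M|z|$ is subharmonic in $\R^3$. For the second, use $\|\na\La^{-1}f\|_{L^2}=\|f\|_{L^2}$ for $f=\theta1_{B(x,2\rho)}$, and \eqref{cac} for the rest of $\theta$.

Each $e^{\sigma\Delta}1$ is superharmonic. The heat representation of $\La^{-1}$ shows that
\begin{equation}\label{V}
|\psi-e^{\sigma\Delta}\psi|\le V_\sigma:=M\int_0^\infty\big|s^{-1/2}-(s-\sigma)^{-1/2}1_{s>\sigma}\big|\,e^{s\Delta}1\,ds\les d^{1/2}\sigma^{1/4},
\end{equation}
and $V_\sigma$ is superharmonic.

Fix $x_0\in\Omega$ and $d=d(x_0)$. Let $\zeta_0$ be a standard cutoff supported in $B(x_0,d/2)$ and equal to $1$ on $B(x_0,d/3)$. Put $m^*=\sum_{\rho\ge d}(d/\rho)\sup_{B(x_0,\rho)}|\theta|$. The harmonic function $e^{-z\La}\theta-e^{-z\La_0}(\zeta_0\theta)$ vanishes on $B(x_0,d/3)\times\{0\}$. By reflection, its derivatives of order $j$ are $O(m^*d^{-j})$ on $B(x_0,d/4)\times[0,Cd]$. In particular,
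\begin{equation}\label{loc}
|\na^j(\La\theta-\La_0(\zeta_0\theta))|\les m^*d^{-1-j}\quad\text{in }B(x_0,d/4).
\end{equation}
The next lemma is deduced from the whole space theory in Appendix 1.

\begin{lemma}\label{int}
The solution is continuous in $\Omega\times[0,\infty)$. For $t>0$ it is $C^1$ in $t$ and $C^\infty$ in $x$. Let $P\ge1$, $\ell=d/P$ and $m>0$. Suppose that for $(t_0-\ell)_+\le t\le t_0$ we have $m^*+d\le Pm$, and $|\psi|\le Pd$, $|\theta|\le m$ in $B(x_0,d/2)$. Then for each $\kappa\in(0,1)$,
\[
|\theta(x,t_0)-\theta(y,t_0)|\le C_\kappa m(|x-y|/\ell)^\kappa,\qquad x,y\in B(x_0,d/8).
\]
\end{lemma}

The equation holds in $H^{-1}(\Omega)$, so
\begin{equation}\label{psit}
\pa_t\psi=-\theta-\La^{-1}\operatorname{div}(u\theta)\in C([0,\infty);L^2).
\end{equation}

\section{Two-phase bounds for the stream function}\label{two}

In this section time is fixed. Define
\[
N_r(x)=r^{-3}\int_{\R^2}\frac{(\psi(y)^2+r^2)^{1/2}}{(1+|x-y|^2/r^2)^{15/8}}\,dy\ge1,\qquad
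J_r=\sum_{r\le\rho\le1}N_\rho,\qquad J(x)=J_{d(x)}(x),
\]
with $J_r=J_1$ for $r>1$. Both $N_r$ and $J_r$ change by bounded factors if $r$ is doubled or $x$ is moved by $O(r)$, and both are $\approx1$ for $r\ge1$. Thus $J(y)\gtrsim J_r(x)$ if $r\ge d(x)$ and $|y-x|\les r$. Also $J\to\infty$ uniformly as $d\to0$.

Given $x\in\Omega$, let $\xi\in\pa\Omega$ be a nearest point, and write $\BB_\rho=\BB(\xi,\rho)$, $B_\rho=B(\xi,\rho)$. Set
\begin{gather*}
s^\pm_\rho=\rho^{-1}\sup_{\BB_\rho}\Psi_\pm,\qquad m^\pm_\rho=\sup_{B_\rho\cap\{\pm\psi>0\}}|\theta|,\qquad a^\pm_\rho=s_\rho^\pm+m_\rho^\pm,\qquad s_\rho=\max_\pm s^\pm_\rho,\\
N^\pm_r=\sum_{\rho\ge r}(r/\rho)^{3/4}a_\rho^\pm,\qquad n_r=\min_\pm N_r^\pm ,
\end{gather*}
where $\sup\emptyset=0$. By \eqref{sub}, $N_r(x)\approx1+N_r^++N_r^-$ for $r\ge d(x)$. Let $\omega_\rho$ be the harmonic measure of $\pa\BB_\rho$ in $\CC\cap\BB_\rho$, extended by $1$ to the rest of $\CC$. By \eqref{beu}, $\omega_\rho\les\sqrt{d/\rho}$.

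The Green potential of $\delta_{\{z=0\}}$ in $\CC\cap\BB_R$ is an expected local time. By \eqref{beu} it is $\les\sum_{\rho\le R}\rho\sqrt{d/\rho}\les\sqrt{dR}$. Since $\Delta\Psi_\pm\ge-2m_R^\pm\delta_{\{z=0\}}$ in $\BB_R$, the maximum principle gives $\Psi_\pm\les a_R^\pm\sqrt{dR}$ there. Hence, for $d(x)\le r\le R$,
\begin{equation}\label{grow}
X_r\les\sqrt{R/r}\,X_R\qquad\text{for }X=a^\pm,\ N^\pm,\ n,\ N,\ J .
\end{equation}
Taking $R\approx\tau$ gives $\tau\les N_\tau\sqrt{d\tau}$. Therefore, at every point,
\begin{equation}\label{Jtau}
\tau/d\les J_\tau^2,\qquad J\les J_\tau^2 .
\end{equation}

We need the formula of \cite{acf} with a source on a plane. See \cite{cjk} for bounded sources.

\begin{lemma}\label{acf}
Let $4r\le R\le1$. Let $h\in H^1_{loc}(\BB_R)$ be bounded and continuous, vanish outside $\CC$, and satisfy $\Delta h=-2\theta\delta_{\{z=0\}}$ in $\CC\cap\BB_R$. Define $s^\pm,m^\pm,a^\pm$ with $h$ in place of $\Psi$. Then
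\[
a_r^+a_r^-\les a_R^+a_R^-+\sum_{r\le\rho\le R}(m_\rho^+a_\rho^-+m_\rho^-a_\rho^+).
\]
\end{lemma}

\begin{proof}
Take $\xi=0$ and put $I_\pm(\rho)=\int_{\BB_\rho}|\na h_\pm|^2|X|^{-1}dX$. By \eqref{dom}, $h$ vanishes on the product of $\R$ with a continuum through $0$ of diameter $\gtrsim r_0$. So Poincar\'e's inequality holds for $h_\pm$ on each $\BB_\rho$. Together with the trace inequality, it bounds the means of $h_\pm$ over $\BB_\rho$ and over $B_\rho$ by $CI_\pm(\rho)^{1/2}$. The mean value and Caccioppoli inequalities for subsolutions now give
\[
\rho s^\pm_{\rho/2}\les I_\pm(\rho)^{1/2}+\rho m_\rho^\pm,\qquad I_\pm(\rho)^{1/2}\les\rho a_{2\rho}^\pm .
\]
Summing over dyadic discs gives $E_\pm:=2\int_{B_\rho}h_\pm|\theta||x|^{-1}dx\les\rho m_\rho^\pm I_\pm^{1/2}$.

Let $\gamma_\pm(\gamma_\pm+1)$, with $\gamma_\pm\ge0$, be the first Dirichlet eigenvalue of $\{\pm h>0\}\cap\pa\BB_\rho$, rescaled to the unit sphere. Integration by parts as in \cite{acf} gives, for a.e.\ $\rho$,
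\[
I_\pm-E_\pm\le\int_{\pa\BB_\rho}\Big(\frac{h_\pm\pa_\rho h_\pm}\rho+\frac{h_\pm^2}{2\rho^2}\Big)\le\frac{\rho I_\pm'}{2\gamma_\pm}.
\]
The Friedland--Hayman inequality \cite{fh} states that $\gamma_++\gamma_-\ge2$. Decrease the two numbers so that their sum is $2$. Then, where $I_+I_->0$,
\[
\rho\frac d{d\rho}\frac{(I_+I_-)^{1/2}}{\rho^2}\ge-\frac{2(I_+I_-)^{1/2}}{\rho^2}\Big(\frac{E_+}{I_+}+\frac{E_-}{I_-}\Big)\ge-C(m_\rho^+a_{2\rho}^-+m_\rho^-a_{2\rho}^+).
\]
Integrate from $2r$ to $R/2$.
\end{proof}

For $0<\gamma\le1$ consider the hypothesis
\begin{equation}\tag{$H_\gamma$}
|\theta|\les J^{\gamma-1}\quad\text{in }\Omega\times[0,\infty).
\end{equation}
It is trivially true for $\gamma=1$. Since $N_\rho=J_\rho-J_{2\rho}$ for $\rho<1$, we have
\begin{equation}\label{sum}
\sum_{r\le\rho\le1}J_\rho^{\gamma-1}N_\rho\les J_r^\gamma .
\end{equation}
Under $(H_\gamma)$, \eqref{grow} and Lemma \ref{acf} therefore yield
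\begin{equation}\label{prod}
N_r^+N_r^-\les\sup_{\rho\ge r}a_\rho^+a_\rho^-\les J_r^\gamma,\qquad n_r\les\min(J_r^{\gamma/2},J_r^\gamma/N_r).
\end{equation}

Next we show that a point where $\psi$ is small is shielded by a nearby large phase.

\begin{lemma}\label{shield}
Assume $(H_\gamma)$. Let $d(x)\le r\le\rho\le1$ and $A=s_r>0$. Then
\[
\omega_\rho(x)\les\frac r\rho\,\frac{1+s_\rho}A+\sqrt{\frac r\rho}\Big(\frac{|\psi(x)|}{rA}+\frac{J_r^\gamma}{A^2}\Big).
\]
\end{lemma}

\begin{proof}
We may assume $\rho\ge4r$ and $A=s_r^+$. Let $h=\Psi-b\,\omega_\rho$ with $b=cA\sqrt{r\rho}$. For small $c$ we have $s_r^+(h)\ge A/2$. For $r\le\rho'\le\rho$, \eqref{grow} gives $b\,\omega_\rho\les A\sqrt{r\rho'}\les\rho'N_{\rho'}$ on $\BB_{\rho'}$. So Lemma \ref{acf}, \eqref{sum} and \eqref{prod} give
\[
A\,s_r^-(h)\les J_r^\gamma+(1+s_\rho)b/\rho .
\]
Insert this in $b\,\omega_\rho(x)\le\psi(x)+rs_r^-(h)$.
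\end{proof}

The quantity that will control the velocity and $\pa_t\psi$ is
\[
\PP(x)=d+d\int_0^\infty(\sigma+d^2)^{-3/2}e^{\sigma\Delta}|\psi|(x)\,d\sigma .
\]
By subordination and Harnack's inequality,
\begin{equation}\label{har}
d^j|\na^j\bp(x)|\les e^{-\td(x)\La}|\psi|(x)\les\PP(x),\qquad \sup_{B(x,d/2)}|\psi|\les\PP(x).
\end{equation}

\begin{prop}\label{key}
We have
\begin{equation}\label{P1}
\PP(x)\les\tau+d\sum_{\rho\ge d}n_\rho\,\omega_\rho(x).
\end{equation}
Under $(H_\gamma)$, for all $r$ with $d(x)\le r\le1$,
\begin{equation}\label{P2}
\PP(x)\les|\psi(x)|+r+rJ_r^\gamma/N_r .
\end{equation}
\end{prop}

\begin{proof}
Let $\rho\approx\sqrt\sigma+d$ and $\rho\ge4d$. Then $e^{\sigma\Delta}1(x)\les\omega_\rho(x)$. Indeed, if $\sigma\ge d^2$, an independent vertical Brownian motion reaches height $\rho$ by time $\sigma$ with probability $\gtrsim1$. If $\sigma<d^2$, then $\omega_\rho(x)\gtrsim1$. By the strong Markov property, $e^{\sigma\Delta}1_{B_R^c}(x)\les\omega_\rho(x)e^{-cR^2/\rho^2}$ for $R\ge2\rho$. Hence $e^{\sigma\Delta}\psi_\pm(x)\les\rho N_\rho^\pm\omega_\rho(x)$. By \eqref{V},
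\[
e^{\sigma\Delta}|\psi|\le|e^{\sigma\Delta}\psi|+2\min_\pm e^{\sigma\Delta}\psi_\pm\les|\psi|+\sqrt{d\rho}+\rho n_\rho\omega_\rho\quad\text{at }x.
\]
Integration in $\sigma$ gives \eqref{P1}.

Let $K=J_r^\gamma$. By \eqref{grow} and \eqref{prod}, $n_\rho\les\sqrt K\max(1,\sqrt{r/\rho})$. So $\PP\les|\psi|+r\sqrt K$, which proves \eqref{P2} if $N_r\le C\sqrt K$.

Otherwise, for $C$ large, the bound $N_r\les1+\sum_{R\ge r}(r/R)^{3/4}s_R$ provides $R\in[r,1]$ with $A:=s_R\gtrsim(R/r)^{2/3}N_r$. For $\rho\le R$ we have $n_\rho\les\sqrt{R/\rho}\,K/A$. These scales contribute $\les\sqrt{dR}\,K/A\les rK/N_r$ to \eqref{P1}. For $R\le\rho\le1$, Lemma \ref{shield} and \eqref{prod} give
\[
d\,n_\rho\omega_\rho(x)\les\frac{dK}A\frac R\rho+\frac{\sqrt K}A\sqrt{\frac R\rho}\Big(|\psi(x)|+\frac{dK}A\Big).
\]
The sum of these terms is $\les|\psi(x)|+rK/N_r$. The scales $\rho>1$ contribute $O(d)$.
\end{proof}

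We also need a consequence of Lemma \ref{shield} for $W_R=R^{-1}\int_0^Re^{-z\La}1\,dz$. By \eqref{tails} and interior estimates, where $d\le5R$,
\begin{equation}\label{W}
d/R\les W_R,\qquad d^j|\na^jW_R|\les\sqrt{d/R},\qquad \La W_R=(1-e^{-R\La}1)/R\gtrsim1/R .
\end{equation}

\begin{coro}\label{corW}
If $\tau(x)\le r\le R\le1$ and $L=\log(4R/r)$, then $W_R(x)\les L^3\big((J_R/J_r)^2+J_r^{-1}\big)$.
\end{coro}

\begin{proof}
Let $A=s_{\rho_0}$ be the largest of the $s_\rho$ with $r\le\rho\le R$. Then $J_r\les J_R+L+LA$. If $J_r\le C(J_R+L)$, the claim follows from $W_R\le1$. Otherwise $A\gtrsim J_r/L\gtrsim1$. Lemma \ref{shield} with $\gamma=1$ gives
\[
e^{-\rho\La}1(x)\le\omega_\rho(x)\les\rho_0/\rho+L^2/J_r\qquad(\rho_0\le\rho\le R).
\]
So $W_R(x)\les L\rho_0/R+L^2/J_r$. Finally, $\rho_0/R\les(J_R/A)^2$ by \eqref{grow}.
\end{proof}

\section{Evolution of the stream function}\label{evo}

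\begin{lemma}\label{Nt}
Under $(H_\gamma)$, $|\pa_tN_r(x)|+|\pa_tJ_r(x)|\les J_r^\gamma/r$ for $d(x)\le r\le1$.
\end{lemma}

\begin{proof}
Let $R\ge r$ and $|g|\le1_{B(x,R)}$. Then $\|\na\La^{-1}g\|_{L^2}\les R$. On the annulus $|y-x|\approx\rho\ge4R$, \eqref{cac} improves this to $R^2/\rho$. By \eqref{psit}, \eqref{sub} and \eqref{sum},
\[
\Big|\int g\,\pa_t\psi\Big|=\Big|\int\theta\,(u\cdot\na\La^{-1}g-g)\Big|\les R^2J_r^\gamma .
\]
Thus $|\pa_tN_r|\les r^{-3}\sum_{R\ge r}(r/R)^{15/4}R^2J_r^\gamma\les J_r^\gamma/r$. Summing over scales gives the bound for $J_r$.
\end{proof}

Let $\mathcal M(s)$ be the supremum of $|\theta|$ over the space-time set $\{J\ge s\}$. For a small constant $c>0$ put
\begin{equation}\label{eps}
\ve(x,t)=\mathcal M(cJ^{1/4})\log(2+J)+J^{-1/2}.
\end{equation}

\begin{lemma}\label{Dt}
At every point of $\Omega\times[0,\infty)$,
\[
|u-\na^\perp\bp|+|\La\bp|\les\ve,\qquad |\pa_t\bp|+|u\cdot\na\bp|\les\ve\,\PP/d .
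\]
\end{lemma}

\begin{proof}
Fix $(x,t)$. Let $R\ge4\td$ be the smallest dyadic number with $J_R\sqrt{d/R}\le J^{-1/2}$. Then $J\le R/d\les J^3$. By minimality, $J_R\sqrt{d/R}\gtrsim J^{-1/2}$, and by \eqref{grow}, $\sqrt{d/R}\les J_R/J$. Hence $J_R\gtrsim J^{1/4}$. It follows that $|\theta|\le m:=\mathcal M(cJ^{1/4})$ on $B(x,R)$, and that $m^*\les m+1/J$. Write $\Theta=e^{-z\La}\theta$.

1) By Lemma \ref{Nt} with $\gamma=1$, $J(x)$ changes by a bounded factor over times of length $d$. So Lemma \ref{int} applies with $P\approx J$, and gives $|\theta(y)-\theta(x)|\les(J|y-x|/d)^{1/2}$. We have $\psi-\bp=\int_0^{\td}\Theta\,dz$. Comparing $\Theta$ with $e^{-z\La_0}(\zeta_0\theta)$ as in \eqref{loc},
\[
|\na(\psi-\bp)(x)|\les m^*+\int_0^{\td}\min\big(m^*,(Jz/d)^{1/2}\big)\frac{dz}z\les\ve .
\]
Together with \eqref{har}, this bounds $u\cdot\na\bp=(u-\na^\perp\bp)\cdot\na\bp$.

2) Let $z_0=\td(x)$ and $g=\bp-\Psi(\cdot,z_0)=\int_{\td}^{z_0}\Theta\,dz$. Then $\La\Psi(\cdot,z_0)(x)=\Theta(x,z_0)=O(m^*)$. Near $x$ we have $|\na^jg|\les m^*d^{1-j}$. On $B(x,\rho)$ with $\rho\ge d$ we have $|g|\les\rho\min(1,m+\rho/R)$. By \eqref{tails}, $|\La g(x)|\les m+\sqrt{d/R}\les\ve$.

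3) By \eqref{psit}, $\pa_t\bp(x)=-\Theta(x,z_0)+\int\theta\,u\cdot\na\Gamma$, where
\[
\Gamma(y)=\pi^{-1/2}\int_0^\infty\sigma^{-1/2}e^{-z_0^2/4\sigma}H(\sigma,x,y)\,d\sigma .
\]
This is the restriction to $z=0$ of twice the Green function of $\CC$ with pole $(x,z_0)$. At distance $\rho$ from the pole, that function is $\les\rho^{-1}\sqrt{d/\rho}$ by \eqref{beu}. By \eqref{cac} and \eqref{sub}, the region $|y-x|\ge R$ therefore contributes at most $C\sum_{R\le\rho\le1}N_\rho\sqrt{d/\rho}\les J^{-1/2}$.

For the rest, use $|\na\Gamma(y)|\les\Gamma(y)/d(y)$, Harnack's inequality, and \eqref{sub} on Whitney discs. The contribution is at most
\[
Cm\int_{B(x,2R)}\Gamma(y)\frac{|\psi(y)|+d(y)}{d(y)^2}\,dy .
\]
Since $\La1\gtrsim1/d$, we have $\int\Gamma(y)d(y)^{-1}dy\les1$. It remains to bound the term with $\psi$ by $C\log(2+J)\PP/d$.

Let $G^\rho=(\rho^{-2}-\Delta)^{-1}$, so that $\Gamma\les\sum_{\rho\ge d}\rho^{-1}G^\rho(x,\cdot)$. Put
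\[
\Phi_\rho=d(x)+\rho^{-2}\int_0^\infty e^{-\sigma/\rho^2}\big(e^{\sigma\Delta}|\psi|+V_\sigma\big)d\sigma,\qquad \tilde U=CJR^{3/4}U .
\]
By \eqref{V}, $\Phi_\rho\ge|\psi|$ and $(\rho^{-2}-\Delta)\Phi_\rho\ge0$. On $B(x,2R)$ we have $|\psi(y)|\les J\sqrt{d(y)R}$, so $|\psi|\le\tilde U$ there.

Let $\eta=1/\log(2+J)$ and $Z=\Phi_\rho^{1-\eta}\tilde U^\eta$. Then $Z\ge|\psi|$ on $B(x,2R)$. Also $Z(x)\les\Phi_\rho(x)$, because $\tilde U(x)\les J^4d(x)$. The geometric mean is concave and homogeneous, so \eqref{U} gives $(\rho^{-2}-\Delta)Z\ge c\eta Z/d^2$. Consequently
\[
G^\rho\big(1_{B(x,2R)}|\psi|/d^2\big)(x)\les\eta^{-1}\Phi_\rho(x).
\]
Finally, $\sum_{\rho\ge d}\rho^{-1}\Phi_\rho(x)\les\PP/d$ by \eqref{V} and the definition of $\PP$.
\end{proof}

\section{Barriers adapted to the flow}\label{bar}

Call a family of functions $0<f_r(x,t)\le1$, indexed by dyadic $r\le1$, \emph{admissible} if $|\na^jf_r|\les r^{-j}f_r$ in $\R^2$ for $j\le2$ and if, for $d(x)\le r\le R\le1$,
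\begin{equation}\label{adm}
|\pa_tf_r|\les1/r,\qquad f_r\gtrsim(r/R)^{3/4}f_R,\qquad \PP\les|\psi|+\mu_r,\quad\text{where }\mu_r=r/f_r .
\end{equation}
Under $(H_\gamma)$ the family
\begin{equation}\label{f}
f_r=N_r/(N_r+J_r^\gamma)
\end{equation}
is admissible. The first and third conditions in \eqref{adm} are Lemma \ref{Nt} and \eqref{P2}. If $J_r\le2J_R$, the second follows from $N_r\gtrsim(r/R)^{3/4}N_R$. Otherwise it follows from $J_r\le2(J_r-J_R)\les(R/r)^{3/4}N_r$.

To an admissible family we associate
\[
T(x,t)=\sum_{r\le1}g_r,\qquad g_r=f_r\,\chi(\td/r)\,\chi(\bp/\mu_r).
\]
Since $\mu_r\ge r$,
\begin{equation}\label{Tb}
\sum_{C\tau\le r\le1}f_r\le T\le1+\log_2(1/d).
\end{equation}

\begin{lemma}\label{clock}
We have $|\na^jT|\les d^{-j}$ for $j=1,2$, and $|D_tT|\les(1+\ve)/d$. For $x,y\in\Omega$,
\[
T(y)\ge T(x)-C\log Z,\qquad Z=2+\frac{|x-y|}{d(x)}+\frac{|\psi(y)|}{\PP(x)} .
\]
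\end{lemma}

\begin{proof}
Call $r$ active at $x$ if $\td\le r$ and $|\bp|\le\mu_r$. Only active scales contribute to $T$ and its derivatives. For them $\PP\les\mu_r$, and $\mu_R\gtrsim(R/r)^{1/4}\mu_r$ for $R\ge r$. Hence
\[
\sum_{r\text{ active}}\big(d/r+\PP/\mu_r\big)\les1 .
\]
By \eqref{har}, $d^j|\na^jg_r|\les d/r+\PP/\mu_r$. By Lemma \ref{Dt},
\[
|D_tg_r|\les\frac1r+\frac{|u|+|D_t\bp|}{\mu_r}\les\frac{1+\ve}d\Big(\frac dr+\frac{\PP}{\mu_r}\Big).
\]
Summation gives the derivative bounds.

If no scale is active at $x$, then $T(x)=0$ and the last claim is clear. Otherwise let $r_1$ be the smallest active scale. For $r\ge CZ^4r_1$ we have $\td(y)\le r/2$ and $|\bp(y)|\le\mu_r(y)/2$. Thus $g_r(y)=f_r(y)\ge g_r(x)-C|x-y|/r$. There are $O(\log Z)$ other active scales, and each contributes at most $1$.
\end{proof}

Let $T_1$ correspond to \eqref{f} with $\gamma=1$. In that case $f_r\approx\log(J_r/J_{2r})$ for $r<1$. By \eqref{Tb} and \eqref{Jtau},
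\begin{equation}\label{T1}
\log(2+J)\les1+T_1,\qquad\text{and hence}\qquad\ve\les1+T_1 .
\end{equation}

\begin{prop}\label{comp}
For each admissible family there is $\alpha_0>0$ with the following property. Let $\varphi\in C^2[0,\infty)$ satisfy $\varphi(0)=0$, $|\varphi''|\le\varphi'\le\alpha_0$, and $(1+\ve)\varphi'(T)\le\alpha_0$ in $\Omega\times[0,\infty)$. Then $|\theta|\les e^{-\varphi(T)}$.
\end{prop}

\begin{proof}
1) Let $B=Ae^{-\varphi(T)}$. By \eqref{Tb}, $B\ge|\theta_0|$ at $t=0$ if $A$ is large and $\alpha_0$ is small. Lemma \ref{clock} gives
\[
d|D_tB|+d|\na B|+d^2|\na^2B|\les\alpha_0B,\qquad B(y)-B(x)\les\alpha_0B(x)Z^{1/2}.
\]
By \eqref{kP}, $\int_{|y-x|>d/4}kZ^{1/2}dy\les1/d$. Using $\La1\gtrsim1/d$, we obtain
\[
(D_t+\La)B\ge(c-C\alpha_0)B/d\ge0 .
\]

2) We do not yet know that $\theta$ tends to $0$ at $\pa\Omega$. We therefore penalize by $h=\log(1+T_1)$. By Lemma \ref{clock} and \eqref{T1}, $h\to\infty$ as $d\to0$, and $d|D_th|+d|\na h|+d^2|\na^2h|\les1$.

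Suppose that $S=\sup_{\Omega\times[0,t_1]}(\theta-B)>0$ for some $t_1$. Put $v=S+B-\theta\ge0$. For $\eta>0$, the function $v+\eta h$ attains its minimum at a point $(x,t)$, and $v(x,t)\to0$ as $\eta\to0$. So $t>0$ for small $\eta$, and $D_tv\le C\eta/d$ at this point.

Let $\zeta_0$ be the cutoff of Section \ref{prel}, centered at $x$. At time $t$ we have $v\ge\zeta_0\,[v(x)-\eta(h-h(x))]$, with equality at $x$. Hence $\La v(x)\le C(v(x)+\eta)/d$. On the other hand, $(D_t+\La)v\ge S\La1\ge cS/d$. This is a contradiction for small $\eta$. The same argument applies to $-\theta$.
\end{proof}

\begin{prop}\label{power}
There is $c_0\in(0,1)$ such that $|\theta|\les J^{-c_0}$.
\end{prop}

\begin{proof}
Apply Proposition \ref{comp} to $T_1$ three times, using \eqref{eps} and \eqref{T1}.

First take $\varphi=a\log(1+T)$ with $a>0$ small. This gives $\mathcal M(s)\les\log(2+s)^{-a}$, and so $\ve\les(1+T_1)^{1-a}$.

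Next take $\varphi=a'((1+T)^a-1)$ with $a'>0$ small. This gives $\mathcal M(s)\les\log(2+s)^{-1}$, and so $\ve\les1$.

Finally take $\varphi=a''T$ with $a''>0$ small.
\end{proof}

Thus $(H_\gamma)$ holds with $\gamma=1-c_0$. Moreover, $\ve$ is bounded and tends to $0$ as $J\to\infty$, and $\theta\to0$ uniformly as $d\to0$.

\section{H\"older regularity}\label{hol}

We first improve the exponent in Proposition \ref{power}.

\begin{prop}\label{sharp}
For each $\beta\in(0,1)$ we have $|\theta|\le C_\beta J_\tau^{-2\beta}$.
\end{prop}

\begin{proof}
Fix $(x_0,t_0)$ and $\gamma=1-c_0$. Unless stated otherwise, $N_r$, $J_r$ and $\tau$ are evaluated at $(x_0,t_0)$. Call a scale $\rho\ge d(x_0)$ \emph{fast} if $N_\rho\ge J_\rho^{1-c_0/2}$, and \emph{slow} otherwise. Let $J_r^{\rm f}$ and $J_r^{\rm s}$ be the products of $J_\rho/J_{2\rho}$ over the fast and over the slow $\rho\ge r$. Then $J_r^{\rm f}J_r^{\rm s}\approx J_r$. We prove that, for all $q>0$ and $\beta\in(0,1)$,
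\begin{equation}\label{fs}
|\theta(x_0,t_0)|\le C_q(J_\tau^{\rm s})^{-q},\qquad|\theta(x_0,t_0)|\le C_\beta(J_\tau^{\rm f})^{-2\beta}.
\end{equation}
A weighted geometric mean of these bounds proves the proposition.

1) \emph{Slow scales.} At a slow scale, \eqref{f} satisfies $f_\rho\gtrsim J_\rho^{c_0/2}\log(J_\rho/J_{2\rho})$. So $T\ge q\log J_\tau^{\rm s}-C_q$ for every $q$. Proposition \ref{comp} with linear $\varphi$ gives the first bound in \eqref{fs}.

2) \emph{The induction over fast scales.} Let $\lambda$ be a small dyadic number, to be fixed at the end. Put $F_r=(J_r^{\rm f})^{-2\beta}$ and
\[
E_r=\{(x,t):\ |x-x_0|\le r,\ (t_0-r)_+\le t\le t_0,\ |\bp(x,t)|\le\lambda^2r\}.
\]
By \eqref{grow}, $F_\rho\les(\rho/R)^\beta F_R$ and $F_R\gtrsim R^\beta$ for $d(x_0)\le R\le\min(\rho,1)$. We show by downward induction on $r\ge d(x_0)$ that $|\theta|\le AF_r$ on $E_r$. Taking $r\approx\tau/\lambda^2$ then gives the second bound in \eqref{fs}.

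For any fixed $J_*$, the claim holds at the scales with $J_r\le J_*$ if $A$ is large. At a slow scale it is inherited from $2r$. So let $r$ be fast with $J_r>J_*$, and put $R=r/\lambda$. Below, $o(1)$ denotes a quantity that tends to $0$ as $J_*\to\infty$ with $\lambda$ fixed, and $C$ does not depend on $\lambda$. In particular $R=o(1)$.

Let $I=[(t_0-2R)_+,t_0]$. By the induction hypothesis, for $t\in I$,
\begin{equation}\label{ih}
|\theta|\le m_0\Big(1+\Big(\frac{|x-x_0|}R\Big)^\beta+\frac{|\bp|}{\lambda^2R}\Big),\qquad m_0=CAF_R .
\end{equation}

3) \emph{The stream function almost has a sign.} By Lemma \ref{Nt}, $J_r(t)\approx J_r$ and $N_r(t)\gtrsim J_r^{1-c_0/2}$ on $I$. By \eqref{prod}, at each time one of $N_r^\pm(t)$ is $\gtrsim J_r^{1-c_0/2}$ and the other is $o(1)$. Since $\Psi$ is continuous in time and $m^\pm\le M$, the large one has the same sign throughout $I$. Say it is $N_r^+$; otherwise replace $\psi$ by $-\psi$ in the barrier below.

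By \eqref{grow} and \eqref{prod}, $N_\rho^-(t)\les\min(J_r,\,J_r^{-c_0/2}\sqrt{\rho/r})$ for $\rho\ge r$. Thus
\[
\sum_{\rho\ge r}N_\rho^-(t)\sqrt{r/\rho}\les J_r^{-c_0/2}\log J_r=o(1).
\]
By \eqref{tails}, for $t\in I$ we obtain
\begin{equation}\label{neg}
\bp_-\le e^{-\td\La}\psi_-=o(1)R\ \text{ on }\overline B(x_0,4R),\qquad
\int_{|y-x_0|>4R}k(x,y)\bp_-(y)\,dy=o(1)\ \text{ on }B(x_0,R).
\end{equation}
Let $\mathcal G$ be the set where $t\in I$, $|x-x_0|<R$ and $\bp<\lambda^2R$. On $\mathcal G$ we have $e^{-\td\La}|\psi|=\bp+2e^{-\td\La}\psi_-\le2\lambda^2R$. Also $\PP\les R$ there, by \eqref{P2} at scale $2R$, and $\ve=o(1)$. So \eqref{har} and Lemma \ref{Dt} give
\begin{equation}\label{good}
|u|\les\lambda^2R/d,\qquad|D_t\bp|+|\La\bp|=o(1)R/d\qquad\text{on }\mathcal G .
\end{equation}

4) \emph{Comparison.} Fix $t_1\in[(t_0-r)_+,t_0]$. Let $\phi\ge0$ be smooth, with $\phi(y)=|y|^2$ for $|y|\le1$, $\phi\ge1$ elsewhere, and $\phi$ constant for $|y|\ge2$. Put $\tilde W=(1-\chi(\td/\lambda^2R))W_R$. By \eqref{W}, $d^j|\na^j(W_R-\tilde W)|\les\lambda$. For $(t_1-R)_+\le t\le t_1$ define
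\[
B=C_1\tilde W+8\Big(\phi\Big(\frac{x-x_0}R\Big)+\frac{t_1-t}R+\frac{\bp}{\lambda^2R}\Big)+C_2\lambda,\qquad w=\pm\frac\theta{m_0}-B .
\]
We estimate $(D_t+\La)B$ on $\mathcal G$. First, $\La\tilde W\ge c/R-C\lambda/d$. Next, $\La f\ge\La_0f$ for $f\ge0$, so $\La$ of the term with $\phi$ is at least $-C/R$. Finally, $|\na\tilde W|\les1/(\lambda R)$. With \eqref{good} this gives
\begin{equation}\label{super}
(D_t+\La)B\ge\frac{cC_1-C}R+\frac{(cC_2-CC_1-C)\lambda-o(1)}d .
\end{equation}

Consider $w$ for $|x-x_0|\le4R$. By \eqref{ih} and \eqref{neg}, $w\le0$ outside $\mathcal G$ and at $t=t_1-R$. It is negative near $\pa\Omega$, because $\theta\to0$ there. If the time interval contains $0$, then $w\le0$ at $t=0$ as well, since $|\theta_0|/m_0\les d/R\les\tilde W+\lambda$.

So a positive maximum of $w$ would be attained in $\mathcal G$, after the initial time. At that point $D_tw\ge0$, and by \eqref{ih} and \eqref{neg},
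\[
\La w\ge-\int_{|y-x_0|>4R}k\,w_+\,dy\ge-C\int_{|y-x_0|>4R}k\Big(\Big(\frac{|y-x_0|}R\Big)^\beta+\frac{\bp_-}{\lambda^2R}\Big)dy\ge-\frac CR .
\]
This contradicts \eqref{super} if $C_1$ and then $C_2$ are chosen large, independently of $\lambda$. Hence $w\le0$.

5) \emph{Conclusion.} Evaluating at $t=t_1$, we get $|\theta|\le CAF_R(W_R+\lambda)$ on $E_r$. Let $Q=J_r/J_R\les\lambda^{-1/2}$. On $E_r$ we have $d+|\psi|\les r$. So \eqref{W} and Corollary \ref{corW} give, for large $J_*$,
\[
W_R+\lambda\les\min\big(\lambda^{1/2},\,Q^{-2}\log^3(1/\lambda)\big)\le\lambda^{(1-\beta)/2}\log^3(1/\lambda)\,Q^{-2\beta}.
\]
Since $Q^{-2\beta}F_R\le F_r$, the induction closes. The constants are chosen in this order: $\lambda$ small, then $J_*$ large, then $A$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
The second bound in \eqref{ap} follows from Proposition \ref{sharp} and \eqref{Jtau}.

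For the first we return to Lemma \ref{acf}. A point $y\in B_\rho$ with $\pm\psi(y)>0$ has $\tau(y)\le\rho(1+s_\rho^\pm)$. Proposition \ref{sharp} with $2\beta=7/4$ and \eqref{grow} give $m_\rho^\pm\les J_\rho^{-7/4}(1+s_\rho^\pm)$. Since $n_\rho\les J_\rho^{1/2}$,
\[
m_\rho^+a_\rho^-+m_\rho^-a_\rho^+\les J_\rho^{-7/4}(1+n_\rho)N_\rho\les J_\rho^{-5/4}N_\rho .
\]
The sum of the right side over all $\rho\le1$ is bounded. So $a_r^+a_r^-\les1$ at all scales, and $n_r\les1$ by the first inequality in \eqref{prod}. Now \eqref{P1} gives
\begin{equation}\label{Ptau}
\PP\les\tau .
\end{equation}
Therefore $f_r\equiv1$ is admissible. For this family $T\ge\log_2(1/\tau)-C$. Proposition \ref{comp} gives $|\theta|\les\tau^{2\alpha}$ for some small $\alpha>0$, and $\tau\les\sqrt d$.
\end{proof}

\begin{coro}\label{scaled}
For $0<\nu<1$, $x_0\in\Omega$, $d=d(x_0)$ and $t\ge0$,
\[
\|\theta(x_0+d\,\cdot\,,t)\|_{C^{1-\nu/2}(B(0,1/8))}\le C_\nu\,d^{\alpha\nu/4}.
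\]
\end{coro}

\begin{proof}
By \eqref{har} and \eqref{Ptau}, $\tau$ varies by a bounded factor on $B(x_0,d/2)$. By Lemma \ref{Dt}, $|\pa_t\bp|\les(|\bp|+d)/d$, so the same is true over times of length $d$. Hence Lemma \ref{int} applies with $P=C\tau(x_0,t)/d$ and $m=C\min(d^\alpha,P^{-1+\nu/4})$. Since $(1-\nu/4)^2\ge1-\nu/2$, we have $mP^{1-\nu/2}\les d^{\alpha\nu/4}$.
\end{proof}

\section{Existence and uniqueness}\label{uni}

\begin{proof}[Proof of Theorem \ref{main}]
1) \emph{Existence.} Let $\zeta_n\in C_c^\infty(\Omega)$ equal $1$ on $\{d>1/n\}$. Add $n^{-1}\Delta\theta$ to the right side of \eqref{sqg}, and replace $u$ by $\na^\perp(\zeta_ne^{\Delta/n}\psi)$. The Galerkin method gives solutions $\theta_n\in L^2(0,\infty;H_0^1)$. Testing with $(\pm\theta_n-\|\theta_0\|_{L^\infty})_+$ gives $|\theta_n|\le\|\theta_0\|_{L^\infty}$.

The energy identity bounds $\theta_n$ in $L^2(0,\infty;\mathcal D(\La^{1/2}))$ and gives $\|\theta_n(t)\|_{L^2}\le e^{-ct}\|\theta_0\|_{L^2}$. Also $\pa_t\theta_n$ is bounded in $L^2_{loc}([0,\infty);H^{-1}_{loc})$. So a subsequence converges strongly in $L^2$, the velocities converge in $L^2_{loc}$, and the limit is a bounded weak solution with $M\le\|\theta_0\|_{L^\infty}$.

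Theorem \ref{apriori} and Corollary \ref{scaled} bound $\theta(t)$ in a H\"older space on $\overline\Omega$, uniformly in $t$. Interpolation with the $L^2$ decay gives the stated estimate. Interior smoothness is Lemma \ref{int}.

2) \emph{The $L^p$ energy.} Let $p>1$ be close to $1$, and put $\nu=1/p'=1-1/p<1/3$. For $\eta\ge0$ let $j_\eta(s)=(|s|-\eta)_+^{p-1}\operatorname{sgn}s$ and
\[
\mathcal E_\eta(f)=\int\frac{j_\eta(f)f}d\,dx+\iint_{|x-y|<d(x)/2}\frac{(j_\eta(f(x))-j_\eta(f(y)))(f(x)-f(y))}{|x-y|^3}\,dx\,dy .
\]
If $\eta>0$ and $f$ is smooth in $\Omega$ and tends to $0$ at $\pa\Omega$, then $j_\eta(f)$ has compact support, and $\int j_\eta(f)\La f\gtrsim\mathcal E_\eta(f)$.

Cover $\Omega$ by discs $Q=B(x_Q,d_Q/100)$, $d_Q=d(x_Q)$, such that the discs $8Q$ have bounded overlap. Let $\zeta_Q$ be a standard partition of unity with $\zeta_Q$ supported in $2Q$. The norm of $f$ on a dilate of $Q$ will mean the norm of $f(x_Q+d_Q\,\cdot)$ on the rescaled disc. Then
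\begin{equation}\label{XE}
\sum_Qd_Q\|j_\eta(f)\|_{W^{\nu,p'}(8Q)}^{p'}\les\mathcal E_\eta(f),\qquad
X(f):=\sum_Qd_Q\|f\|^p_{W^{1/3,p}(8Q)}\les\mathcal E_0(f).
\end{equation}
The first bound follows from $|j_\eta(a)-j_\eta(b)|^{p'-1}\les|a-b|$. The second follows from H\"older's inequality and $(j_0(a)-j_0(b))(a-b)\gtrsim|a-b|^2(|a|+|b|)^{p-2}$.

Let $\theta$ and $\tilde\theta$ be bounded weak solutions with data $\theta_0$. All the preceding estimates apply to both. Test their equations with $j_\eta(\theta)$ and $j_\eta(\tilde\theta)$, and let $\eta\to0$. This shows that $X(\theta)$ and $X(\tilde\theta)$ are integrable in time. Hence so is $X(\delta)$, where $\delta=\tilde\theta-\theta$.

Put $v=\na^\perp\La^{-1}\delta$. Then $\pa_t\delta+\tilde u\cdot\na\delta+\La\delta=-v\cdot\na\theta$. For $\eta>0$ it follows that
\begin{equation}\label{en}
\frac1p\frac d{dt}\int(|\delta|-\eta)_+^p+c\,\mathcal E_\eta(\delta)\le\Big|\int j_\eta(\delta)\,v\cdot\na\theta\Big| .
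\end{equation}

3) \emph{The nonlinear term.} The product of a $W^{\nu,p'}$ function and a $W^{\nu,p}$ function lies in $B^\nu_{1,\infty}$. The gradient of a $C^{1-\nu/2}$ function lies in $B^{-\nu}_{\infty,1}$. By Corollary \ref{scaled},
\[
\Big|\int\zeta_Qj_\eta(\delta)\,v\cdot\na\theta\Big|\les d_Q^{1+\alpha\nu/4}\|j_\eta(\delta)\|_{W^{\nu,p'}(3Q)}\|v\|_{W^{\nu,p}(3Q)} .
\]
Let $\alpha_1=\alpha(p-1)/4$. By \eqref{XE}, the right side of \eqref{en} is at most
\[
\frac c2\,\mathcal E_\eta(\delta)+CY,\qquad Y=\sum_Qd_Q^{1+\alpha_1}\|v\|^p_{W^{\nu,p}(3Q)} .
\]

To estimate $v$, split $\delta$ by a cutoff that equals $1$ on $4Q$ and is supported in $8Q$. On the near part, the kernel of $\La^{-1}$ differs from that of $\La_0^{-1}$ by a function that is smooth at scale $d_Q$, so Calder\'on--Zygmund theory applies.

On the far part, the kernel of $\La^{-1}$ is $\les G(x,y)/d(y)$. Indeed, $G$ is the integral in $z$ of the Green function of $\CC$, and Harnack's inequality applies for $|z|\le d(y)$. Each $x$-derivative of the kernel costs a factor $1/d_Q$. With $\Phi=G(|\delta|/d)$ we obtain
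\[
\|v\|_{W^{\nu,p}(3Q)}\les\|\delta\|_{W^{\nu,p}(8Q)}+d_Q^{-1}\inf_Q\Phi .
\]
Fix $p$ so close to $1$ that Lemma \ref{wt} of Appendix 2 holds with $s=p-1-\alpha_1$. This is possible because $\alpha$ does not depend on $p$. The lemma gives
\[
\int\Phi^pd^{\alpha_1-p-1}\les\int|\delta|^pd^{\alpha_1-1}.
\]
Now interpolate $W^{\nu,p}$ between $L^p$ and $W^{1/3,p}$, and use that $d^{\alpha_1}$ is small near $\pa\Omega$. For every $\eta'>0$ we get $Y\le\eta'X(\delta)+C_{\eta'}\|\delta\|_{L^p}^p$.

Integrate \eqref{en} in time and let $\eta\to0$, using Fatou's lemma. By \eqref{XE}, the integral of $X(\delta)$, which is finite, can be absorbed on the left. Thus $\|\delta(t)\|_{L^p}^p\le C\int_0^t\|\delta\|_{L^p}^p$, and $\delta=0$.
\end{proof}

\section{Appendix 1: The interior estimate}

Let $b$ be a spatially smooth, bounded, divergence free field on $\R^2$, and let $S(t,s)$ be the solution operator of $\pa_t+b\cdot\na+\La_0$. For $0<t-s\le1$ and $2\le q<\infty$,
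\begin{equation}\label{lin}
\|S(t,s)F\|_{C^\kappa}\le C(t-s)^{-\kappa-2/q}\|F\|_{L^q}
\end{equation}
holds in the following two cases.
\begin{enumerate}
\item[(i)] It holds for some $\kappa>0$, with $\kappa$ and $C$ controlled by $\|b\|_{L^\infty BMO}$. This is \cite[Theorems 1 and 2]{cv}, after scaling and a change of frame.
\item[(ii)] It holds for every $\kappa<1$, with $C$ controlled by $\|b\|_{L^\infty C^{\kappa_0}}$, for any $\kappa_0\in(0,1)$. This follows from \cite[Theorem 1]{cv} and \cite[Theorem 1.1]{si}. The latter bounds the interior $L^\infty C^{1,\kappa_0}$ norm of a solution by its sup norm and the local $L^\infty C^{\kappa_0}$ norm of the force.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{int}]
The function $\psi_1=\psi-\La_0^{-1}(\zeta_0\theta)$ extends harmonically to $B(x_0,d/3)\times\R$. Hence $|\na^j\psi_1|\les Pd^{1-j}$ in $B(x_0,d/4)$. Let $\ell'=c\ell$. The mollification of $u$ at scale $\ell'$ is $O(P+M\log(P/c))$. For small $c$, its trajectory $y(t)$ through a given point of $B(x_0,d/8)$ at time $t_0$ moves less than $d/16$ in time $\ell'$.

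Put $\vartheta(x,s)=(\zeta_0\theta)(y(t)+\ell'x,t)$, where $t=t_0+\ell's\ge0$ and $-1\le s\le0$. Then $|\vartheta|\le\min(m,M)$, and in $B(0,4)$
\[
\pa_s\vartheta+b\cdot\na\vartheta+\La_0\vartheta=f,\qquad b=\na^\perp\La_0^{-1}(\zeta_1\vartheta)+b_1 .
\]
Here $\zeta_1$ is a fixed cutoff equal to $1$ on $B(0,6)$. By \eqref{loc}, $|\na^jf|\les m^*/P\le m$. The divergence free field $b_1$ has bounded derivatives of every order $j\ge1$. It is itself bounded, because a weighted mean of $b$ vanishes. Cutting off its stream function, we make $b$ a global field bounded in $L^\infty BMO$.

Let $\zeta$ be a space-time cutoff, supported in $B(0,3)$ and vanishing at $s=-1$. Then $w=\zeta\vartheta$ solves the linear equation on $\R^2$ with zero data and force
\[
\zeta f+\vartheta(\pa_s\zeta+b\cdot\na\zeta)+[\La_0,\zeta]\vartheta .
\]
This force is $O(m)$ in $L^\infty L^q$ for every $q\in[2,\infty)$. If the time interval reaches $t=0$, use instead $w=\zeta(\vartheta-\vartheta|_{t=0})$. The additional force obeys the same bound, because $\zeta\vartheta|_{t=0}$ has Lipschitz norm $O(m+\ell)=O(m)$.

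Mollify $w$ and $b$ at scale $\eta$. Both lie in $L^2H^{1/2}$, so $\operatorname{div}((bw)_\eta-b_\eta w_\eta)\to0$ in $L^1$, by the commutator identity of \cite{cet}. The solution operator is a contraction in $L^1$. Therefore Duhamel's formula and \eqref{lin} with large $q$ give $\|w\|_{L^\infty C^\kappa}\les m$.

By (i) this holds for some $\kappa>0$. Then $b$ is H\"older continuous in a smaller cylinder. Repeating the argument there with (ii) gives every $\kappa<1$. For $|x-y|\gtrsim\ell$ the asserted bound follows from $|\theta|\le m$.

Continuity in time follows from weak continuity and these spatial bounds. For $t>0$, iterating the estimate of \cite{si} on localized difference quotients gives smoothness in $x$. The equation then shows that $\pa_t\theta$ is continuous.
\end{proof}

\section{Appendix 2: A weighted bound for Green potentials}

In a smooth domain the following estimate holds for $0\le s<p-1$. The proof shows that rough boundaries cost only $O((p-1)^2)$ in this range. This second order effect is familiar from Makarov's work on harmonic measure \cite{ma}.

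\begin{lemma}\label{wt}
Let $0<a<1$. If $p>1$ is close enough to $1$ and $s=a(p-1)$, then for $0\le F\le C/d$ and $\Phi=GF$,
\[
\int_\Omega\Phi^pd^{-2-s}\les\int_\Omega F^pd^{2p-2-s}.
\]
\end{lemma}

\begin{proof}
By \eqref{U}, $\Phi\to0$ at $\pa\Omega$. So $g=(\Phi-\eta)_+^{p/2}$ has compact support for $\eta>0$. Let $D$ be a disc of radius $r_0/4$, and let $\zeta$ be a cutoff supported in $\frac12D$. By \eqref{dom}, the components of $\Omega\cap D$ are simply connected. Let $\varrho$ be their conformal radius. Then
\[
\varrho\approx d\ \text{ on }\operatorname{supp}\zeta,\qquad|\na\varrho|\le4,\qquad\Delta\log\varrho=-4/\varrho^2,\qquad\|f/\varrho\|_{L^2}\le\|\na f\|_{L^2}\ \text{ on }H_0^1(\Omega\cap D).
\]
These are the theorems of Koebe and Bieberbach, Liouville's equation, and the conformal image of Hardy's inequality in the half plane.

Put $w=\zeta^2\varrho^{-s}$. Testing $-\Delta\Phi=F$ with $(\Phi-\eta)_+^{p-1}w$ gives
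\[
\int F(\Phi-\eta)_+^{p-1}w=\frac{4(p-1)}{p^2}\int|\na g|^2w-\frac1p\int g^2\Delta w .
\]
We have $\Delta w\le(4s+16s^2)w/\varrho^2+Cd^{-1-s}$. Hardy's inequality for $f=g\zeta\varrho^{-s/2}$ gives
\[
\|\sqrt w\,\na g\|_{L^2}\ge(1-2s)\|g\sqrt w/\varrho\|_{L^2}-C\|gd^{-s/2}\|_{L^2}.
\]
The resulting coefficient of $\int g^2w/\varrho^2$ is
\[
\frac{4(p-1)}{p^2}(1-2s)^2-\frac{4s+16s^2}p=4(1-a)(p-1)+O((p-1)^2),
\]
which is positive for $p$ close to $1$. Summing over finitely many discs,
\[
\int g^2d^{-2-s}\les\int F(\Phi-\eta)_+^{p-1}d^{-s}+\int g^2d^{-1-s}.
\]
Apply Young's inequality to the first term on the right. Absorb the part of the second term where $d$ is small. The remaining part is $\les\|\Phi\|_{L^p}^p$. By \eqref{tails} and Gaussian bounds, $\|G(\cdot,y)\|_{L^2}\les d(y)^{1/4}$. Hence $\|\Phi\|_{L^p}\les\int Fd^{1/4}$, and $\|\Phi\|_{L^p}^p\les\int F^pd^{2p-2-s}$ for $p$ close to $1$. Let $\eta\to0$.
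\end{proof}

\end{document}
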